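# The norm-preserving extension problem in the polydisc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for every $N$, the holomorphically convex subsets of $\mathbb D^N$ from which bounded holomorphic functions extend with the same norm. They are the holomorphic retracts and the graphs over Roman surfaces. No algebraicity is assumed. In particular, the surface $x+y+z=xy+yz+zx$ in $\mathbb D^3$ has the extension property although it is not a retract, while every extension set of dimension other than two is a retract.

## 1. Introduction

Let $\mathcal A$ be either the polydisc algebra $A(\mathbb D^N)$ or $H^\infty(\mathbb D^N)$, and write $\|f\|_V=\sup_V|f|$. A nonempty set $V\subset\mathbb D^N$ has the *extension property* if every $f\in\mathcal A$ agrees on $V$ with some $F\in H^\infty(\mathbb D^N)$ of norm $\|f\|_V$. For $\mathcal A=A(\mathbb D^N)$ this is equivalent, by Montel's theorem, to the usual polynomial extension property.

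Every dense set has this property, so one assumes that $V$ is *$\mathcal A$-convex*:
$$V=\{z\in\mathbb D^N:\ |f(z)|\le\|f\|_V\ \text{ for all } f\in\mathcal A\}.$$
This covers algebraic sets, relatively polynomially convex sets, and zero sets of bounded holomorphic functions. For $\mathcal A=H^\infty$ it is no restriction, since a set has the extension property exactly when its hull does.

### Previous results

The problem of describing these sets goes back to Rudin [17, §7.5]. Holomorphic retracts are the obvious examples. By Heath and Suffridge [8], they are the graphs over coordinate polydiscs.

- Agler and McCarthy [3] proved that in $\mathbb D^2$ there are no other relatively polynomially convex examples.
- Guo, Huang and Wang [7] proved the same for algebraic sets in $\mathbb D^3$ that have a linear norm-one extension operator.
- Kosiński and McCarthy [11], for $N=3$, and Maciaszek [15], for all $N$, proved it for algebraic curves. The paper [11] asks whether extension sets must be retracts.
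- Kosiński and Zwonek [14] showed that the non-retract
$$\mathcal K=\{z\in\mathbb D^3:\ z_1+z_2+z_3=z_1z_2+z_2z_3+z_3z_1\}$$
is a *Carathéodory set*: its Carathéodory distance is the restriction of that of the polydisc. Kosiński and McCarthy [12] classified the algebraic Carathéodory sets in $\mathbb D^3$.
- In [13] they introduced Roman surfaces, which generalize $\mathcal K$. They asked whether these have the extension property, even for three-point data, and whether they satisfy an Andô inequality.

### New results

For $a\in\mathbb C$ put
$$\Phi_a(s,p)=\frac{p-as}{1-\bar as}.$$
Given points $a_1,\dots,a_n\in\mathbb C$, not all on one real line, define the *Roman surface*
$$R_a=\{z\in\mathbb D^n:\ \text{the } n\times3 \text{ matrix with rows } (z_j,\ a_j-\bar a_jz_j,\ 1)\text{ has rank}\le2\}.$$
It is parametrized by $z_j=\Phi_{a_j}(s,p)$. Up to rotations these are the weak Roman surfaces of [13]. When the $a_j$ are the cube roots of unity, the rotation $z_j\mapsto a_jz_j$ carries $R_a$ onto $\mathcal K$. A *graph over $R_a$* is a set $\{(x,h(x)):x\in R_a\}$, where $h:R_a\to\mathbb D^{N-n}$ is holomorphic and $N\ge n$.

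Say that $V$ has the *$k$-point property* if, for every $f\in\mathcal A$ and any $k$ points of $V$, some $F\in H^\infty(\mathbb D^N)$ with $\|F\|\le\|f\|_V$ agrees with $f$ at those points.

**Theorem A.** *For a nonempty $\mathcal A$-convex set $V\subset\mathbb D^N$ the following are equivalent.*

1. *$V$ has the extension property.*
2. *$V$ is an analytic set with the three-point property.*
3. *$V$ is a retract or, after an automorphism of $\mathbb D^N$, a graph over a Roman surface.*
4. *$V$ is an analytic set, and every bounded holomorphic operator-valued function on $V$ extends to $\mathbb D^N$ with the same norm.*

*If $\dim V\le2$, the two-point property suffices in (2).*

Recall that $F$ is in the *Schur–Agler class* if $\|F(T)\|\le1$ for all commuting tuples $T$ of strict contractions.

**Theorem B.** *Every holomorphic operator-valued function on $R_a$ of norm at most one extends to a Schur–Agler function on $\mathbb D^n$. Consequently $\|f(T)\|\le\|f\|_{R_a}$ for every matrix polynomial $f$ and every commuting tuple $T$ of strict contractions annihilated by the polynomials that vanish on $R_a$. No graph over $R_a$ is a retract.*

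This answers Questions 2(a)–(c) and 3 of [13] affirmatively, and the retract question of [11] negatively for every $\mathbb D^N$ with $N\ge3$. By Theorem A, the Carathéodory set $\mathcal K\times\mathbb D$ is not an extension set. According to [13], no such example was known.

The main theorem of [13] asserts that every algebraic Carathéodory set is a graph over a product of discs and Roman surfaces. Section 7 gives a three-dimensional counterexample, and our proofs use no result of [13]. We do borrow its strategy of studying tangent vectors with many coordinates of equal modulus. Lemmas 4 and 5 below are versions of lemmas in [13].

## 2. Proof of Theorem B

### Geometry

Give $\mathbb P^2$ the real structure $\iota[u:s:p]=[\bar p:\bar s:\bar u]$, and let $o=[1:0:0]$. A *real projection* is a nonconstant quotient $\pi$ of linear forms with $\pi\circ\iota=1/\bar\pi$. Its fibres are the lines through a real point, its *centre*. A fibre over a point of $\mathbb D$ contains no other real point. The real projections vanishing at $o$ are the functions $\eta\Phi_a$ with $|\eta|=1$, where $\Phi_a=(p-as)/(u-\bar as)$ has centre $[\bar a:1:a]$.

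A point $z\in\mathbb D^n$ lies in $R_a$ exactly when the lines $\{\Phi_{a_j}=z_j\}$ are concurrent. Two such lines with different centres meet in a single, non-real point. Hence $(\Phi_{a_j})_j$ maps
$$G_a=\{[u:s:p]:\ |p-a_js|<|u-\bar a_js|\ \text{ for all } j\}$$
biholomorphically onto $R_a$.

Column operations show that replacing $a_j$ by $\kappa(a_j-a_0)$, with $\kappa>0$, does not change $R_a$. In this section we may therefore assume that $0$ is interior to the convex hull of the $a_j$. Choose $t_j>0$ with $\sum t_j=1$ and $\sum t_ja_j=0$. We have
$$|u-\bar as|^2-|p-as|^2=|u|^2-|p|^2-2\operatorname{Re}\bar a(s\bar u-\bar sp).\tag{2.1}$$
Averaging with the weights $t_j$ gives $|p|<|u|$ on $G_a$. Taking $u=1$, we obtain
$$G_a=\{(\beta+\bar\beta p,\,p):\ \beta\in Q,\ p\in\mathbb D\},\qquad Q=\{\beta:\ 2\operatorname{Re}\bar a_j\beta<1\ \text{ for all } j\}.\tag{2.2}$$
In particular $R_a$ is a connected manifold.

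### Extension

We use Agler's interpolation theorem in its dual form ([1]; see [5] and [2, Ch. 11] for matrix values):

> A matrix-valued function $f$ on a finite set $Y\subset\mathbb D^n$ has a Schur–Agler extension if $\|f(T)\|\le1$ for every tuple $T$ of simultaneously diagonalizable contractive matrices with joint eigenvalues in $Y$.

The Schur–Agler class is compact under pointwise weak convergence. By compressing the values of $f$ and exhausting $R_a$ by finite sets, it therefore suffices to prove $\|f(T)\|\le1$ in the following situation: $f$ is holomorphic and matrix-valued on $G_a\cong R_a$ with $\|f\|\le1$, and $T$ is as above with joint eigenvalues in $R_a$.

Let $(h_i)$ be a basis of joint eigenvectors, with eigenvalues corresponding to $(s_i,p_i)\in G_a$. We may assume $\|T_j\|<1$. Indeed, add to the inner product a small multiple of one that makes the $h_i$ orthonormal, and let the multiple tend to zero at the end.

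Define $Sh_i=s_ih_i$ and $Ph_i=p_ih_i$. Since $T_j(1-\bar a_jS)=P-a_jS$,
$$1-P^*P-2\operatorname{Re}\bar a_j(S-S^*P)>0 .$$
Averaging shows that $1-P^*P>0$. Put
$$D=(1-P^*P)^{1/2},\qquad A=D^{-1}(S-S^*P)D^{-1}.$$
Then the numerical range of $A$ lies in $Q$. (This is the "fundamental operator" from the theory of the symmetrized bidisc [4, 6, 16].) Since
$$D(AD+A^*DP)=S-S^*P+(S^*-P^*S)P=D^2S,$$
we have
$$(A+p_iA^*)Dh_i=s_iDh_i.\tag{2.3}$$

Every eigenvalue of $A+pA^*$ has the form $\beta+\bar\beta p$ with $\beta\in Q$. By (2.2), the Riesz calculus in the first variable defines a holomorphic matrix function
$$\Psi(p)=f(A+pA^*,\,p),\qquad p\in\mathbb D.$$

We claim that $\|\Psi\|\le1$. The matrix $e^{-i\theta}A+e^{i\theta}A^*$ is Hermitian for real $\theta$. By Rellich's theorem [9, II.6.1], for complex $\theta$ near a real $\theta_0$ it has a holomorphic spectral decomposition $\sum\mu_k(\theta)E_k(\theta)$, and the $E_k(\theta_0)$ are mutually orthogonal projections. For $p=e^{2i\theta}\in\mathbb D$,
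$$\|\Psi(p)\|=\Big\|\sum_k f(e^{i\theta}\mu_k(\theta),p)\otimes E_k(\theta)\Big\|\le1+\sum_k\|E_k(\theta)-E_k(\theta_0)\|.$$
The maximum principle proves the claim.

The Pick matrix $\big[(1-\Psi(p_k)^*\Psi(p_i))/(1-\bar p_kp_i)\big]$ is therefore positive. Apply it to vectors $v_i\otimes Dh_i$. With $f_i=f(s_i,p_i)$, (2.3) gives $\Psi(p_i)(v_i\otimes Dh_i)=f_iv_i\otimes Dh_i$. Also $\langle Dh_i,Dh_k\rangle=(1-p_i\bar p_k)\langle h_i,h_k\rangle$. Hence
$$\Big\|\sum f_iv_i\otimes h_i\Big\|^2\le\Big\|\sum v_i\otimes h_i\Big\|^2 ,$$
which says that $\|f(T)\|\le1$. This proves the extension statement.

Suppose $f$ is a polynomial and $F$ is its extension. By Cartan's Theorem B, the entries of $F-f$ lie in the ideal of $\mathcal O(\mathbb D^n)$ generated by the polynomials vanishing on $R_a$. So $f(T)=F(T)$ for the tuples in Theorem B, which gives the inequality.

Finally, the sup norm on $T_0R_a$ is $\max_j|dp-a_j\,ds|$. Every vertex of the convex hull of the $a_j$ is needed in this maximum, whereas for a two-dimensional retract two coordinates suffice, by [8] and the Schwarz lemma. So $R_a$ is not a retract. If $r$ were a retraction onto the graph of $h$, and $\tilde h:\mathbb D^n\to\mathbb D^{N-n}$ extended $h$, then the first $n$ components of $r(x,\tilde h(x))$ would retract $\mathbb D^n$ onto $R_a$. ∎

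Theorem B gives (3)⇒(4) in Theorem A, and (4)⇒(1) is trivial. If (1) holds, then by $\mathcal A$-convexity $V$ is the common zero set of the functions $F-f$, so (2) holds. Sections 3–6 prove (2)⇒(3).

## 3. Consequences of the two-point property

From now on $V$ is an $\mathcal A$-convex analytic set with the two-point property. These hypotheses, and the three-point property, are invariant under automorphisms. Write
$$\|z\|=\max_j|z_j|,\qquad I(z)=\{j:|z_j|=\|z\|\},\qquad z_I=(z_j)_{j\in I}.$$
The first lemma localizes an idea of P. Thomas (appendix to [3]).

**Lemma 1.** *Let $0,q\in V$, with $q\ne0$ and $I=I(q)$. Then $q$ is not isolated in $Y=\{z\in V:z_I\in\mathbb Cq_I\}$.*

*Proof.* Rotate so that $q_j=r>0$ for $j\in I$. Let $\mathfrak A$ be the uniform closure of $\mathcal A|_V$, with spectrum $\mathfrak M$. For $x\in\mathbb D^N$ and $f\in\mathcal A$ we have $f-f(x)\in\sum_j(z_j-x_j)\mathcal A$. So, by $\mathcal A$-convexity, the characters lying over $\mathbb D^N$ are exactly the evaluations at points of $V$.

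Put $\Lambda f=(f(q)-(1-r^2)f(0))/r$. For $F\in H^\infty(\mathbb D^N)$, the number $\Lambda F$ is the Poisson integral at $r$ of the boundary function $\bar\zeta F(\zeta q/r)$. By the two-point property, $\Lambda$ has norm at most $1$ on $\mathfrak A$. Represent it by a measure $\nu$ on $\mathfrak M$ with $\|\nu\|\le1$.

The function $h=|I|^{-1}\sum_{j\in I}z_j$ satisfies $\Lambda h=1$. Hence $\nu$ is carried by $\{|h|=1\}$. This set omits $0$ and $q$, and lies in
$$\mathfrak Y=\{\chi\in\mathfrak M:\chi(z_i)=\chi(z_j)\text{ for } i,j\in I\},$$
which is the spectrum of a quotient of $\mathfrak A$. If $q$ were isolated in $Y$, it would be isolated in $\mathfrak Y$. Shilov's idempotent theorem would then give $f\in\mathfrak A$ equal to $1$ at $q$ and to $0$ on the rest of $\mathfrak Y$. This yields $1/r=\Lambda f=\int f\,d\nu=0$, a contradiction. ∎

**Lemma 2.** *$V$ is irreducible.*

*Proof.* Otherwise we may assume $0\in V\setminus W$ for some irreducible component $W$. Choose $g\in\mathcal O(\mathbb D^N)$ vanishing on all the other components, with $g(x)\ne0$ at some $x\in W$. Fix $\|x\|<r<1$. For small $\varepsilon>0$, the function $\psi=|g|^\varepsilon/\|z\|$ on $W\cap\{\|z\|\le r\}$ attains its maximum only where $\|z\|<r$ and $g\ne0$. Among the maximizers choose $y$ of largest Euclidean norm.

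Lemma 1 gives a nonconstant analytic disc in $W$ through $y$ on which $\|z\|=|z_j|$ for a fixed $j$. On this disc $\log\psi$ is harmonic, hence constant. The Euclidean norm then has a maximum on the disc at $y$, which is impossible. ∎

**Lemma 3.** *Let $0$ be a regular point of $V$, let $q\in V\setminus\{0\}$, and let $I=I(q)$. Then some $X\in T_0V$ has $\|X\|=1$ and $X_I=q_I/\|q\|$.*

*Proof.* Fix $0<\varepsilon<\|q\|$. In the compact set
$$\{z\in V:\ z_I\in\mathbb Cq_I,\ \ \varepsilon\le\|z\|=\|z_I\|\le\|q\|\}$$
choose $y$ of least norm and, subject to this, with $J=I(y)$ maximal. By maximality, the compact set $\{z\in V:z_J=y_J,\ \|z\|=\|y\|\}$ is open in the analytic set $V\cap\{z_J=y_J\}$. It is therefore finite.

It follows that $z_J$ is nonconstant on an analytic disc through $y$ supplied by Lemma 1. The norm can be decreased along this disc, so $\|y\|=\varepsilon$. Let $\varepsilon\to0$, take a limit point of $y/\varepsilon$, and multiply by a unimodular constant. ∎

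Let $d=\dim V$. A point is a retract, so assume $d\ge1$. Delete every coordinate that is constant on $V$. Whenever $z_j=m(z_i)$ on $V$, with $i\neq j$ and $m\in\operatorname{Aut}\mathbb D$, delete one of the two. This affects neither the hypotheses nor the conclusion.

Local holomorphic isometries of $\mathbb D$ are automorphisms. So the real-analytic Hermitian forms
$$\kappa_j=|dz_j|^2/(1-|z_j|^2)^2$$
are now nonzero and pairwise distinct on a dense open subset of $V_{\rm reg}$.

For $x\in V_{\rm reg}$, let $V_x$ be the image of $V$ under the maps $z_j\mapsto(z_j-x_j)/(1-\bar x_jz_j)$, and put $T_x=T_0V_x$. For a $d$-dimensional subspace $T\subset\mathbb C^N$, call a set $B$ of $d$ indices a *basis* if $X\mapsto X_B$ is injective on $T$. Call $X\in T$ *simple* if $\|X\|=1$ and $I(X)$ is a basis.

Given a basis $B$ and $j\notin B$, write $X_j=\sum_{i\in B}c_{ji}X_i$ and
$$g_j(\omega)=\Big(\sum_{i\in B}c_{ji}\omega_i\Big)\Big(\sum_{i\in B}\bar c_{ji}\omega_i^{-1}\Big)-1.\tag{3.1}$$
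When $X_B=\omega\in\mathbb T^B$, this equals $|X_j|^2-1$. It vanishes identically only if exactly one $c_{ji}$ is nonzero, and that one is unimodular.

**Lemma 4.** *If the functions $|X_j|$ are pairwise distinct on $T$, then $T$ contains a simple vector.*

*Proof.* Otherwise, take the product of the $g_j(X_B)$ over all $B$ and $j\notin B$, and clear denominators. This gives a nonzero polynomial $G$ on $T$ that vanishes at every unit vector $X$ for which $I(X)$ contains a basis.

Choose a maximizer of $|G|$ on the closed unit ball with as many unimodular coordinates as possible. These coordinates contain no basis, so they are constant on some complex line through the maximizer. By the maximum principle, $G$ is constant on that line. Moving along it makes one more coordinate unimodular, a contradiction. ∎

**Lemma 5.** *If $X\in T_x$ is a limit of simple vectors of $T_x$, there is a holomorphic map $\phi_X:\mathbb D\to V_x$ with $\phi_X(0)=0$ and $\phi_X'(0)=X$. Its components with $j\in I(X)$ are $X_j\lambda$.*

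*Proof.* By Montel's theorem and the Schwarz lemma, it suffices to construct $\phi_X$ for simple $X$. Let $B=I(X)$ and
$$W=\{z\in V_x:\ z_B=\lambda X_B\text{ and }\|z\|=|\lambda|\text{ for some }\lambda\in\mathbb D\}.$$
By Lemma 3, $I(z)=B$ for all $z\in W\setminus\{0\}$. So $W$ is open and closed in the analytic set $V_x\cap\{z_B\in\mathbb CX_B\}$, which near $0$ is a smooth curve tangent to $X$. The map $\lambda:W\to\mathbb D$ is proper, its fibre over $0$ is $\{0\}$, and it is a local isomorphism there. The component of $W$ through $0$ is thus a one-sheeted cover of $\mathbb D$. ∎

**Lemma 6.** *Suppose that some simple vector in $T_x$ has $I(X)=B$, and that $g_j\le0$ on $\mathbb T^B$ for all $j\notin B$. Then $V$ is a retract.*

*Proof.* Simple vectors are dense in the torus $\{X_B\in\mathbb T^B\}$. Write $V_x$ near $0$ as $z_j=\alpha_j(z_B)$. By Lemma 5, $\alpha_j(\lambda\omega)$ extends to a self-map of $\mathbb D$ for every $\omega\in\mathbb T^B$. The homogeneous terms of $\alpha_j$ are then bounded by $1$ on $\mathbb T^B$. So its series converges on $\mathbb D^B$, and $|\alpha_j|<1$ there. The graph of $\alpha$ lies in $V_x$, and equals $V_x$ by Lemma 2. ∎

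Lemmas 4 and 6 settle the case $d=1$.

## 4. Recognizing Roman surfaces

**Lemma 7.** *Let $M\subset\mathbb D^n$, $n\ge3$, be a smooth surface germ at $0$ on which any two of $z_1,z_2,z_3$ are coordinates. Suppose there is a real-analytic map $X:M\to\mathbb T^n$ such that $\lambda X(x)\in M_x$ for all $x\in M$ and small $\lambda$. Then $M$ is parametrized near $0$ by*
$$z_j=X_j(0)\,\Phi_{a_j}(s,p)$$
*for some $a_1,\dots,a_n\in\mathbb C$.*

*Proof.* **Algebraicity.** The given curve through the point of $M$ with $(z_1,z_2)=(0,\xi)$ has the form $t\mapsto(t,m_2^\xi(t),\dots,m_n^\xi(t))$ with $m_j^\xi\in\operatorname{Aut}\mathbb D$. Replace $\bar\xi$ by an independent variable $\eta$. This gives a holomorphic family of curves $\gamma_{\xi,\eta}:\mathbb P^1\to(\mathbb P^1)^n$ with Möbius components, which lie in $M$ for small $t$.

Since $m_2^\xi(0)=\xi$ and $\operatorname{Aut}\mathbb D$ is totally real in $PGL_2(\mathbb C)$, the map $(\xi,\eta)\mapsto m_2^{\xi,\eta}$ is an immersion. In particular, the curves $\gamma_{0,\eta}$ form a nonconstant family through $0$.

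For Möbius maps $m_j$ fixing $0$, the condition that the germ of $(t,m_2(t),\dots,m_n(t))$ lie in $M$ is a system of polynomial equations in their coefficients, as one sees by comparing Taylor series. The solution set therefore contains an irreducible algebraic curve through $\gamma_{0,0}$. The corresponding rational curves cover an open part of $M$ and lie in an irreducible algebraic surface $\Sigma\subset(\mathbb P^1)^n$. Hence $M\subset\Sigma$.

The curves $\gamma_{\xi,\bar\xi}$ are Zariski dense in $\Sigma$ and invariant under $z\mapsto(1/\bar z_j)_j$. So this involution acts on $\Sigma$, and on its minimal desingularization $\tilde\Sigma$.

**A plane model.** For $(\xi,\eta)$ outside a proper analytic set, the curves lift to a holomorphic family in $\tilde\Sigma$. They are embedded, because $z_1=t$. Let $C$ be one of them. The two parameters give two independent sections of its normal bundle, so $C^2\ge1$.

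Let $H_j$ be the fibre class of $z_j$, and let $H=H_1+H_2+H_3$. Then $H_j\cdot C=1$, $H_j^2=0$, and $H_i\cdot H_j\ge1$ for $i<j\le3$. The Hodge index theorem gives
$$6\,C^2\le H^2C^2\le(H\cdot C)^2=9,$$
so $C^2=1$.

The cotangent bundle of $\tilde\Sigma$, restricted to any of the lifted curves, is an extension of negative line bundles. Hence $\tilde\Sigma$ has no nonzero holomorphic $1$-form, and $H^1(\tilde\Sigma,\mathcal O)=0$. The sequence
$$0\to\mathcal O\to\mathcal O(C)\to\mathcal O_{\mathbb P^1}(1)\to0$$
now shows that $|C|$ defines a birational morphism $\tilde\Sigma\to\mathbb P^2$ carrying the curves to lines.

The involution preserves $|C|$. It thus induces an antiholomorphic involution of $\mathbb P^2$, and every such involution is conjugate to $\iota$. Each $z_j$ has degree one on a general line, so it is a real projection $\pi_j$.

**Normalization.** As in Section 2, for $z\in M$ the lines $\{\pi_j=z_j\}$ meet in a unique non-real point. This identifies $M$ with an open subset of $\mathbb P^2$. Choose coordinates in which $0$ corresponds to $o$ and the involution is $\iota$. Then $\pi_j=\eta_j\Phi_{a_j}$ with $|\eta_j|=1$.

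The curve $\gamma_{0,0}$ is a limit of real lines and passes through $o$, so it is the line $s=0$. Thus $(\eta_j)$ is a unimodular multiple of $X(0)$. A change of coordinates $(u,p)\mapsto(e^{-i\theta}u,e^{i\theta}p)$ removes the multiple. ∎

## 5. Dimension at least three

Suppose that $d\ge3$ and that $V$ is not a retract. We show that the three-point property fails.

### 5.1. A local normal form

**Proposition 8.** *After an automorphism, $0$ is a regular point of $V$, and the indices split as $L\sqcup B'\sqcup L'$ with $|B'|=d-2$, so that:*

- *there are local coordinates $(s,p,z_{B'})$ on $V$ in which $z_j=\Phi_{a_j}(s,p)$ for $j\in L$, and the $a_j$ are not collinear;*
- *the tangent vector $X$ at $0$ with $ds=0$, $dp=1$ and $dz_i=1$ for $i\in B'$ satisfies $|X_l|<1$ for $l\in L'$.*

*Proof.* By Lemma 4 there are an open set $U\subset V_{\rm reg}$ and a basis, say $B=\{1,\dots,d\}$, such that every $T_x$ with $x\in U$ contains a simple vector with $I(X)=B$. Write $z_j=\alpha_j(z_B)$ on $U$. The coefficients in (3.1) are
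$$c_{ji}(x)=\frac{1-|x_i|^2}{1-|x_j|^2}\,\partial_i\alpha_j(x_B).$$
Where $c_{ji}\ne0$, the Levi form of $\log|c_{ji}|$ is $\kappa_j-\kappa_i$. The $\kappa_i$ are distinct, so after shrinking $U$ we may assume:

- each $c_{ji}$ vanishes everywhere or nowhere;
- for each $j$, the nonzero numbers among $1,|c_{j1}|,\dots,|c_{jd}|$ are distinct;
- the set $J=\{j>d:\sum_i|c_{ji}|>1\}$ does not depend on $x$.

By Lemma 6, $J\neq\emptyset$. For $j\notin J$ we have $g_j\le0$ on $\mathbb T^d$, with nowhere dense zero set.

**Step 1: a hypersurface of limits of simple vectors.** Let $j\in J$, so that $g_j$ takes both signs on $\mathbb T^d$. At a critical point of $g_j$ on its zero set, the nonzero terms $c_{ji}\omega_i$ have real ratios. With two such terms this cannot happen, since the point would be a global extremum. With three or more, it confines $\omega$ to a set of codimension at least two.

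Take a path $\theta\mapsto(\omega_i^0e^{i\theta v_i})_i$ from a point where all $g_j<0$ to a point where some $g_j>0$. By Sard's theorem we can perturb $\omega^0$ so that all zeros of the $g_j$, $j\in J$, along the path are simple and interior. These zeros depend analytically on $(x,\omega^0)$. On an open set of such parameters, one fixed $j\in J$ has the first zero.

We obtain an open piece $\mathcal W$ of the hypersurface $\{g_j=0\}\subset U\times\mathbb T^d$, on which $d_\omega g_j\ne0$, and whose points $(x,\omega)$ represent limits of simple vectors of $T_x$. Shrink $\mathcal W$ so that each $g_l$ is either identically zero or negative on it.

**Step 2: $\alpha_j$ depends on exactly two variables.** Drop the index $j$, and suppose that the nonzero coefficients are $c_1,\dots,c_k$ with $k\ge3$.

We first show that the Laurent polynomial $g$ is irreducible. Put $e=\sum_{i\ge2}c_i\omega_i$ and $e^*=\sum_{i\ge2}\bar c_i/\omega_i$. Then
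$$\omega_1g=c_1e^*\omega_1^2+(ee^*+|c_1|^2-1)\omega_1+\bar c_1e .$$
The three coefficients have no common factor, because $|c_1|\ne1$. If $g$ were reducible, the discriminant
$$\big(ee^*-(1+|c_1|)^2\big)\big(ee^*-(1-|c_1|)^2\big)$$
would be a square. Fix unimodular $\omega_3,\dots,\omega_k$ with $v=\sum_{i\ge3}c_i\omega_i\ne0$. The two factors have no common root in $\omega_2$, so each must have a double root. But $ee^*-\tau$ has a double root only when $\tau=(|c_2|\pm|v|)^2$. Hence $\{1,|c_1|\}=\{|c_2|,|v|\}$, contrary to the choice of $U$.

Let $q_x$ be the quadratic Taylor term at $0$ of the function that expresses $z_j$ through $z_B$ on $V_x$. By Lemma 5, $q_x(\omega)=0$ for $(x,\omega)\in\mathcal W$. For fixed $x$, these $\omega$ form a maximally totally real piece of the complex hypersurface $\{g=0\}$. So the polynomial $\omega_1\cdots\omega_k\,g$, which has degree $k\ge3$, divides $q_x$. Thus $q_x=0$ for an open set of $x$.

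Computing the mixed derivative in the first two variables, we get
$$\frac{\partial_1\partial_2\alpha}{\partial_1\alpha\;\partial_2\alpha}=-\frac{2\bar\alpha}{1-|\alpha|^2}$$
on an open set. The left side is holomorphic and the right side is not. Hence $k=2$, and we may assume $\alpha_j=\alpha_j(z_1,z_2)$.

**Step 3: the Roman surface.** Now $\mathcal W$ is given locally by $\omega_2=\tau(x_1,x_2)\,\omega_1$, with $\tau$ real-analytic. If $g_l=0$ on $\mathcal W$, then
$$\Big|(c_{l1}+\tau c_{l2})\omega_1+\sum_{i\ge3}c_{li}\omega_i\Big|=1$$
on an open subset of $\mathbb T^{d-1}$. So exactly one coefficient here is nonzero, and it is unimodular. As $|c_{li}|\ne1$, we conclude that $\alpha_l$ also depends only on $z_1,z_2$.

Let $L$ consist of $1$, $2$ and all such $l$, and let $B'=\{3,\dots,d\}$. Fix a point of $\mathcal W$. Move its base point to $0$, and rotate so that its tangent vector has $X_l=1$ for all $l\in L\cup B'$. By Lemma 5, the projection of $V$ near $0$ to $\mathbb D^L$ satisfies the hypotheses of Lemma 7, with $z_j$ in the role of $z_3$. This gives the parametrization.

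If $a_1,a_2,a_j$ were collinear, $dz_j$ would be a real combination of $dz_1$ and $dz_2$ at $0$. That would contradict $d_\omega g_j\ne0$. ∎

### 5.2. The three-point obstruction

Assume that $V$ has the three-point property. The test curve below is suggested by Kosiński's solution of the three-point Pick problem [10].

A finite non-collinear planar set lies in a closed disc whose boundary contains three of its points. After translating and dilating the $a_j$, and relabelling, we may therefore assume that

- $|a_j|\le1$ for all $j\in L$;
- $1,2,3\in L$, and $a_1,a_2,a_3$ are distinct and unimodular;
- $4\in B'$.

Let $c=a_4$ be a large negative multiple of a nonzero interior point of the triangle $a_1a_2a_3$. Then $|c|>1$, and there are $t_j>0$ with $\sum_1^4t_j=1$ and $\sum_1^4t_ja_j=0$.

Put $y=-z$. For small $\varepsilon>0$ define a curve germ $\gamma$ in $V$ by
$$s=-\varepsilon\lambda,\quad p=(2\varepsilon^2-1)\lambda^2,\quad y_4=\Phi_c(\varepsilon\lambda,\lambda^2),\quad y_i=\lambda^2\ \ (i\in B'\setminus\{4\}).$$
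For $j\in L$,
$$y_j=-\varepsilon a_j\lambda+(1-2\varepsilon^2+\varepsilon^2|a_j|^2)\lambda^2+O(\lambda^3).$$
In particular,
$$y_j\circ\gamma=\Phi_{a_j}(\varepsilon\lambda,\lambda^2)+O(\lambda^3)\qquad(1\le j\le4).\tag{5.1}$$

A jet $b_1\lambda+b_2\lambda^2$ belongs to a self-map of $\mathbb D$ whenever $|b_2|\le1-|b_1|^2$. All coordinates of $\gamma$ satisfy this condition. For $l\in L'$ this holds because $b_1=O(\varepsilon)$ and $|b_2|\to|X_l|<1$ as $\varepsilon\to0$. So $\gamma$ has the same 2-jet as some holomorphic map $\mathbb D\to\mathbb D^N$.

For a polynomial $f$, let $\Lambda f$ be the coefficient of $\lambda^2$ in $f\circ\gamma$. Apply the three-point property at $\gamma(0),\gamma(\delta),\gamma(2\delta)$ and let $\delta\to0$. This gives $F$ with $\|F\|\le\|f\|_V$ and $F\circ\gamma=f\circ\gamma+O(\lambda^3)$. By Cauchy's estimate, $|\Lambda f|\le\|f\|_V$.

Represent $\Lambda$ by a measure $\nu$ on $\overline V$ with $\|\nu\|\le1$. Put $\mu=|\nu|$, and let $\mathcal H$ be the closure of the polynomials in $L^2(\mu)$.

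The linear function $\sigma=(y_1-y_2)/(a_2-a_1)$ satisfies $\sigma\circ\gamma=\varepsilon\lambda+O(\lambda^3)$. The 2-jet of $f\circ\gamma$ is thus determined by $\Lambda f$, $\Lambda(\sigma f)$ and $\Lambda(\sigma^2f)$. So the jet map extends to a bounded surjection $\mathcal H\to\mathbb C[\lambda]/(\lambda^3)$ that respects multiplication by polynomials. Let $e_0,e_1,e_2$ be the preimages of $1,\lambda,\lambda^2$ orthogonal to its kernel.

By (5.1), $y_j(e_0-\varepsilon\bar a_je_1)$ has the same jet as $e_2-\varepsilon a_je_1$. The latter has least norm among elements with that jet, so
$$\|e_2-\varepsilon a_je_1\|\le\|y_j(e_0-\varepsilon\bar a_je_1)\|\le\|e_0-\varepsilon\bar a_je_1\|\qquad(1\le j\le4).$$
Square, and average with the weights $t_j$. The cross terms vanish, leaving $\|e_2\|\le\|e_0\|\le\|1\|\le1$. On the other hand, $1=\int e_2\,d\nu\le\|e_2\|\,\|1\|$. So equality holds throughout. With $S=\varepsilon e_1$ and $P=e_2$ we obtain, $\mu$-almost everywhere,
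$$|P|=1,\qquad y_j(1-\bar a_jS)=P-a_jS\quad(1\le j\le4).\tag{5.2}$$

By (5.2), $\det(y_j,\ a_j-\bar a_jy_j,\ 1)_{j\le3}=0$ almost everywhere. Since $V$ is irreducible, $z=-y$ satisfies the equation of the Roman surface on all of $\overline V$, that is, $\det(y_j,\ a_j+\bar a_jy_j,\ 1)_{j\le3}=0$. Adding the two gives $\det(y_j,a_j,1)_{j\le3}=0$. So almost everywhere $y_j=\tau-\sigma a_j$ for $j\le3$, for some function $\tau$.

Substitute this into (5.2). Since $|a_j|=1$ and the vectors $(1),(a_j),(\bar a_j)\in\mathbb C^3$ are independent,
$$S=\sigma,\qquad\tau\sigma=0,\qquad P=\tau+\sigma^2 .$$
Almost everywhere on $\{\sigma\ne0\}$ we therefore have $P=\sigma^2$ and $|\sigma|=1$. There, by the case $j=4$ of (5.2), the polynomial $h=\bar cy_4+\sigma-c$ equals $(\sigma-c)/(1-\bar c\sigma)$, which is unimodular. Consequently
$$\varepsilon^2|c|^m=|\Lambda(\sigma^2h^m)|\le1\qquad\text{for all }m\ge0 .$$
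This contradicts $|c|>1$, and proves (2)⇒(3) for $d\ge3$.

## 6. Dimension two

Let $d=2$, and suppose that $V$ is not a retract. Only the two-point property is used here.

For each $k$, the condition $|X_j|=1$ defines a circle in the complex line $\{X\in T_x:X_k=1\}$, provided $X_j$ is nonconstant on that line. Call $x\in V_{\rm reg}$ *generic* if

- the $|X_j|$ are pairwise distinct on $T_x$, so that these circles are distinct; and
- every transversal crossing of two circles that is a unit vector remains a unit vector for all base points near $x$.

Transversal crossings depend real-analytically on $x$. The second condition removes only boundaries of closed sets, so generic points are dense.

For generic $x$, let $E(x)$ be the set of $k$ such that $I(X)=\{k\}$ for some $X\in T_x$. For $k\in E(x)$, the *cell*
$$K_k=\{X\in T_x:\ X_k=1=\|X\|\}$$
is a finite intersection of discs and has interior. Call $j$ a *neighbour* of $k$ if $\partial K_k$ contains an arc of the circle $|X_j|=1$. Then $j\in E(x)$, and $k$ is a neighbour of $j$. If $l\ne k$ is not a neighbour, then $K_k\cap\{|X_l|=1\}$ is finite.

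The cells cover the sphere $\mathbb P(T_x)$, so the neighbour graph on $E(x)$ is connected. All but finitely many points of $\partial K_k$ are simple. Let $E$ be the union of the sets $E(x)$ over all generic $x$.

### Step 1. For generic $x$, we have $\|z\|=\|z_{E(x)}\|$ on $V_x$

By Lemma 3, there is a proper analytic subset $Z\subset V_x$, made of $0$ and finitely many sets $\{z_l=cz_k\}$ with $|c|=1$, such that:

$(*)$ if $z\notin Z$ and $k\in I(z)\cap E(x)$, then every other element of $I(z)$ is a neighbour of $k$.

On the connected set $V_x\setminus Z$, the closed condition $I(z)\cap E(x)\ne\emptyset$ is thus equivalent to the open condition $I(z)\subset E(x)$. It holds somewhere near $0$, hence on all of $V_x\setminus Z$. The claim follows by continuity.

### Step 2. Corners

By Lemma 6, no cell is a disc. Let $X$ be a corner of $K_k$, between sides belonging to $j$ and $j'$. These two circles cross transversally. By genericity, the crossing remains a boundary point of the cell at all nearby base points, and hence a limit of simple vectors. Lemmas 5 and 7, followed by a translation making $a_k=0$, give
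$$z_k=p,\qquad z_j=X_j\frac{p-a_js}{1-\bar a_js},\qquad z_{j'}=X_{j'}\frac{p-a_{j'}s}{1-\bar a_{j'}s}.\tag{6.1}$$
Near $X$, the cell is given by $|1-a_j\,ds|\le1$ and $|1-a_{j'}\,ds|\le1$. So its exterior angle $\vartheta\in(0,\pi)$ at $X$ is the angle between $a_j$ and $a_{j'}$.

By (6.1), $z_{j'}$ is a Möbius transform of $z_j$, with coefficients polynomial in $p=z_k$. For $p=e^{2i\theta}$, (2.1) becomes
$$|1-\bar as|^2-|p-as|^2=-4\operatorname{Im}(se^{-i\theta})\operatorname{Im}(ae^{-i\theta}).$$
So for $p\in\mathbb T$ outside a closed arc of length $2\vartheta$, this Möbius map is an automorphism of $\mathbb D$. For $p$ in the interior of that arc, it interchanges $\mathbb D$ and its exterior.

The composition of these maps around $\partial K_k$ is the identity. Hence almost every $p\in\mathbb T$ lies in an even number of the arcs, and their union has length at most $\sum\vartheta$. The sides of $K_k$ are strictly curved, so $\sum\vartheta<2\pi$. We conclude:

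$(**)$ there is an open arc $J\subset\mathbb T$ such that, for $z_k\in J$, all the transition maps between neighbours of $k$ are automorphisms of $\mathbb D$.

Let $\mathbb F(x)$ be the field of meromorphic functions on $V$ generated by the $z_j$ with $j\in E(x)$. By (6.1) and the connectedness of the neighbour graph, any two neighbours generate $\mathbb F(x)$. For the same reason, the antilinear involution $f\mapsto\overline{f\circ\iota}$ of $\mathbb F(x)$ is the same for all corners, and it sends $z_j$ to $1/z_j$ for each $j\in E(x)$.

### Step 3. The field $\mathbb F=\mathbb F(x)$ does not depend on $x$

Suppose $k\in E$, $j\ne k$ and $dz_j\wedge dz_k\equiv0$. Lemma 5, applied to a boundary point of a cell $K_k$, gives $z_j=g(z_k)$ for a holomorphic $g:\mathbb D\to\mathbb D$. Since $g$ is not an automorphism, $j\notin E$.

Hence the set $V^\circ$ of regular points at which the $dz_j$, $j\in E$, are pairwise independent is the complement of a proper analytic subset. It is connected. For $x\in V^\circ$, apply Lemma 4 to the projection of $T_x$ to $\mathbb C^E$. It gives a vector with exactly two maximal coordinates in $E$, and these two indices are neighbours at all nearby generic points. So the field is constant near each point of $V^\circ$, and hence constant.

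### Step 4. A boundary face

Let $k\in E$. Normalize so that $0$ is generic and $k\in E(0)$. Fix a neighbour $i$ of $k$, and put $p=z_k$ and $w=z_i$. By Step 3, $z_j=r_j(p,w)$ with $r_j$ rational, for every $j\in E$. Let $J$ be as in $(**)$.

*Claim: if $(p_0,w_0)\in J\times\mathbb D$, then every $(p,w)\in\mathbb D^2$ near $(p_0,w_0)$ is attained on $V$.*

For small $\delta$ let
$$\Omega=\{(p,w):\ p\in\mathbb D,\ |p-p_0|<\delta,\ |r_j(p,w)|<|p|\text{ for all neighbours } j \text{ of } k\}.$$
By $(**)$, each fibre of $\Omega$ over $p$ is an intersection of Euclidean discs that contain a fixed neighbourhood of $w_0$. So $\Omega$ is connected.

Let $V_\Omega$ be the preimage of $\Omega$ in $V$. By $(*)$, the set where $I(z)=\{k\}$ is open and closed in $V_\Omega\setminus Z$. It is also nonempty. Indeed, take a simple $X\in K_k$ with $I(X)=\{k,i\}$, and take $p\in\mathbb D$ near $p_0$. The point $\phi_X(p)$ has $I=\{k,i\}$, and $z_i/z_k$ is an open map near it.

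The closure of this set in $V_\Omega$ is therefore a nonempty union of irreducible components. On it $\|z\|=|p|$, so it maps properly to $\Omega$. A finite map from a surface to the connected surface $\Omega$ is onto, which proves the claim.

### Step 5. $E(x)=E$ for all generic $x$, and any two coordinates in $E$ generate $\mathbb F$

Keep the notation of Step 4. Choose $p_0\in J$ such that, for each $j\in E\setminus\{k\}$, the numerator and denominator of $r_j$ remain coprime and keep their degrees in $w$ at $p=p_0$. Then $r_j(p_0,\cdot)$ is nonconstant by Step 3, and bounded by $1$ on $\mathbb D$ by Step 4. So it maps $\mathbb D$ into $\mathbb D$.

Take generic points $x^m\in V$ with $(p,w)\to(p_0,0)$. Among the coordinates in $E$, only $x^m_k$ tends to $\mathbb T$. By Step 1, $k\in E(x)$ for every generic $x$. As $k\in E$ was arbitrary, $E(x)=E$.

Now let $j\in E\setminus\{k\}$. Since $j\in E(x^m)$, the chain rule gives
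$$1-|r_j|^2\le|\partial_pr_j|\,(1-|p|^2)+|\partial_wr_j|\,(1-|w|^2)\qquad\text{at }x^m .$$
In the limit, $r_j(p_0,\cdot)$ attains equality in the Schwarz–Pick lemma. So $r_j$ has degree one in $w$, and $\mathbb F=\mathbb C(z_k,z_j)$.

### Step 6. A common plane

Fix a corner $X$ at the generic point $0$. Use (6.1) to identify $\mathbb F$ with the function field of $\mathbb P^2$. By Step 2, $z_j\circ\iota=1/\bar z_j$ for all $j\in E$.

Let $L$ be the set of $j\in E$ for which $z_j$ is a quotient of linear forms. Then $|L|\ge3$, and $z_j=\eta_j\Phi_{a_j}$ for $j\in L$. Because $L\subset E(0)$, each $|dp-a_j\,ds|$ is somewhere strictly larger than the others. So the $a_j$ are distinct vertices of their convex hull.

Suppose $l\in E\setminus L$, and write $z_l$ as a quotient of coprime forms of degree $m\ge2$. By Step 5, $z_l$ has degree one on a general line through the centre of $z_j$, for each $j\in L$. So both forms vanish to order at least $m-1$ at each centre. The line joining two centres is not a common component of the forms, so $2(m-1)\le m$. Thus $m=2$, and the fibres of $z_l$ form a pencil of conics through all the centres.

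If $|L|\ge4$, this is the pencil of conics through the vertices of a convex quadrilateral in the real affine plane $\{[\bar a:1:a]\}$. That pencil contains an ellipse. The ellipse is an $\iota$-invariant fibre, so $|z_l|=1$ on it. It meets the line at infinity $s=0$ in two conjugate non-real points, one of which is $[1:0:p]$ with $|p|<1$. That point corresponds to $\phi_X(p)\in V$, where $|z_l|<1$. This is a contradiction.

So either $L=E$ or $|L|=3$. In the second case, apply the real quadratic Cremona transformation based at the three centres. It turns every $z_j$ with $j\in E$ into a real projection. It is a local isomorphism at $o$, because $o$ lies on no side of the triangle of centres.

In both cases, after a change of plane coordinates and a rotation, $z_j=\Phi_{a_j}$ for all $j\in E$, with the $a_j$ not collinear. So $z\mapsto z_E$ maps the irreducible surface $V$ into the connected manifold $R_a$. By Step 1 this map is proper, and its fibre over $0$ is $\{0\}$. It is a local isomorphism at $0$. It is therefore finite of degree one, hence biholomorphic. Thus $V$ is a graph over $R_a$, and Theorem A is proved. ∎

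## 7. Carathéodory sets of higher dimension

The following example shows that the classification of Carathéodory sets stated in [13] is incomplete. Identify $\mathbb D$ with the upper half-plane $\mathbb H$.

**Proposition 9.** *The algebraic threefold*
$$V=\{(x_1,\,x_2,\,x_3,\,x_1x_2,\,x_1x_3,\,x_2x_3,\,x_1x_2x_3)\}\cap\mathbb H^7$$
*is totally geodesic, and hence a Carathéodory set. It is not biholomorphic to a product of discs and Roman surfaces.*

*Proof.* The substitution $x_j=e^{i\pi u_j}$ identifies $V$ with the tube
$$\Omega=\Big\{u\in\mathbb C^4:\ \sum u_j=1,\ \operatorname{Re}u_j>0\Big\}.$$
For a nonempty proper subset $I\subset\{1,2,3,4\}$, let $\ell_I(u)=\sum_{j\in I}u_j$. It takes values in the strip $0<\operatorname{Re}<1$. Up to the symmetry $\ell_{I^c}=1-\ell_I$, these functions correspond to the seven coordinates. We use the standard duality argument for geodesics in tubes; compare [18].

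Given $u\ne v$ in $\Omega$, choose a holomorphic $\phi:\mathbb D\to\Omega$ with $\phi(0)=u$, $\phi(r)=v$ and $r>0$ minimal. Then $(u,v)$ is not interior to the convex set $\{(\psi(0),\psi(r)):\psi\in\mathcal O(\mathbb D,\Omega)\}$. Otherwise, a convex combination with the constant map $u$ would give an interpolating disc with real parts bounded away from zero, and a small linear correction would decrease $r$. So $\phi$ maximizes a nonconstant real-linear functional of $(\psi(0),\psi(r))$.

The boundary values $g_j=\operatorname{Re}\psi_j$ form a partition of unity on $\mathbb T$. By the Herglotz formula, the functional equals
$$\sum_j\int_{\mathbb T}g_j(\zeta)A_j(\zeta)\,|\zeta-r|^{-2}\,|d\zeta|,$$
where the $A_j$ are real-affine functions on the plane, not all equal. For the maximizer $\phi$, each $g_j$ vanishes almost everywhere on $\{A_j<\max_iA_i\}$. No $g_j$ vanishes identically, so each $A_j$ is maximal on some arc.

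List the distinct functions in the cyclic order in which they are maximal. A difference of two of them changes sign at most twice, so the list contains no pattern $A\dots A'\dots A\dots A'$. Some function therefore occurs only once. (Otherwise take two closest occurrences of one function; any function between them would recur outside.)

Let $I$ be the set of indices of that function. Then $\operatorname{Re}\ell_I\circ\phi$ is the harmonic measure of a proper arc, so $\ell_I\circ\phi$ maps $\mathbb D$ conformally onto the strip. Thus $\phi$ is a complex geodesic of $\mathbb H^7$ lying in $V$.

At $u=(\frac14,\frac14,\frac14,\frac14)$, the Carathéodory distance has infinitesimal norm proportional to
$$\max_I\frac{|\ell_I(X)|}{\sin(\pi|I|/4)},\qquad\sum X_j=0 .$$
Near $X=(3,-1,-1,-1)$ this equals $\sqrt2\,|X_1|$. By symmetry, all four forms $X_1,\dots,X_4$ are needed to express the norm, and any three of them are independent. For the product of a disc with a bidisc or a Roman surface, the norm is a maximum of moduli of linear forms of which all but one lie in a two-dimensional space. So $V$ is not such a product. ∎

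Theorem A classifies the $\mathcal A$-convex analytic Carathéodory sets of dimension at most two. We do not classify Carathéodory sets of higher dimension. By Theorem A, those that are not retracts never have the extension property.
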